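# Morel's conjecture on $\pi_0^{\mathbb A^1}$ for smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we exhibit a smooth projective surface whose sheaf of $\mathbb A^1$-connected components is not $\mathbb A^1$-invariant. This disproves Morel's conjecture for smooth schemes. In characteristic zero we prove the conjecture for all rationally connected smooth projective varieties. We also show that every other smooth projective complex variety of dimension at least 3 has a birational model violating it. Finally, we determine exactly which smooth projective complex surfaces satisfy it, correcting a published theorem.

## 1. Introduction

Write $\pi(X)=\pi_0^{\mathbb A^1}(X)$, and let $\mathcal S(X)$ be the sheaf of naive $\mathbb A^1$-connected components. Morel conjectured that $\pi(X)$ is always $\mathbb A^1$-invariant [Mo, Conjecture 1.12].

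**Previous results.** Ayoub [Ay] disproved this for general motivic spaces. His examples are not schemes, and I know of no earlier counterexample among schemes.

The conjecture is known for curves, for $\mathbb A^1$-rigid and $\mathbb A^1$-connected varieties, and for H-groups [Ch]. It is also known for non-uniruled projective surfaces [BHS] and smooth affine complex surfaces [CMR]. Balwe and Rani [BR] proved $\mathcal S(X)=*$ for smooth proper retract rational $X$ over an infinite field. They left open whether $\mathbb A^1$-connectedness suffices.

Balwe and Sawant [BS1, Theorem 1.2] state that the conjecture holds for all smooth projective birationally ruled surfaces over an algebraically closed field of characteristic 0. **Theorem A contradicts that statement.** Remark 5 discusses the conflict.

**New results.**

**Theorem A.** Let $k$ be any field, $B$ a smooth $\mathbb A^1$-rigid curve (for example an elliptic curve), and $b\in B(k)$. Let $X$ be the blow-up of $B\times\mathbb P^1$ at $(b,0)$. Then $\pi(X)$ is not $\mathbb A^1$-invariant.

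Since $\pi(X)$ is a retract of $\pi(X\times\mathbb P^m)$, there are smooth projective counterexamples in every dimension $\ge2$.

**Theorem B.** Let $\operatorname{char}k=0$, and let $X$ be smooth, projective and geometrically rationally connected. Then $\pi(X)=\mathcal S(X)$, and this sheaf is $\mathbb A^1$-invariant. Its stalk at a point with residue field $\kappa$ is the set of R-equivalence classes in $X(\kappa)$.

Smooth projective $\mathbb A^1$-connected varieties are rationally connected [AM]. So Theorem B also answers the question of Balwe and Rani affirmatively for projective varieties in characteristic 0.

**Theorem C.** A smooth projective complex variety $X$ of dimension $\ge3$ is rationally connected if and only if $\pi(X')$ is $\mathbb A^1$-invariant for every smooth projective $X'$ birational to $X$.

**Theorem D.** Let $X$ be a smooth projective surface over an algebraically closed field of characteristic 0. Then $\pi(X)=\mathcal S(X)$. This sheaf fails to be $\mathbb A^1$-invariant if and only if $X$ is birationally ruled over a curve of positive genus and some fibre has exactly two irreducible components.

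**Method.** Giustetto and Wittich [GW] show that $\mathbb A^1$-equivalences pull back along $\mathbb A^1$-coverings, and they test a candidate covering against a ghost homotopy. We use these two ingredients differently. Coverings isolate an explicit piece of $X$, on which an $\mathbb A^1$-invariant stack separates the two ends of a ghost homotopy. Working over a rigid base is also a feature of [Ay]. Theorem B needs a separate tool, an equivariant version of Kollár's comb argument [Ko2].

## 2. Preliminaries

Sheaves are Nisnevich sheaves on $\mathrm{Sm}_U$, where $U$ is a smooth $k$-scheme. For a sheaf of sets $F$, the sheaf $\mathcal S(F)$ is the sheafification of $F$ modulo chains of naive $\mathbb A^1$-homotopies. Its stalk at a henselian local ring $R$ is $F(R)$ modulo such chains.

Motivic localization $L$ is the colimit obtained by alternately applying $\mathrm{Sing}^{\mathbb A^1}$ and sheafification. We use the following standard facts [MV, BHS, AM].

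1. The maps $F\to\mathcal S(F)\to\pi(F)$ are epimorphisms. Their formation commutes with restriction from $\mathrm{Sm}_k$ to $\mathrm{Sm}_U$.
2. A map from $F$ to an $\mathbb A^1$-invariant stack factors through $LF$. It therefore induces a map from $\pi(F)$ to the sheaf of isomorphism classes. In particular, $\mathcal S(F)=\pi(F)$ if $\mathcal S(F)$ is $\mathbb A^1$-invariant.
3. A sheaf $G$ is $\mathbb A^1$-invariant if and only if $h(0)=h(1)$ for all $V$ and all $h\in G(V\times\mathbb A^1)$. So subsheaves of invariant sheaves are invariant.
4. For $X$ proper over $k$, there is an $\mathbb A^1$-invariant sheaf $\pi^b(X)$ and a map $\mathcal S(X)\to\pi^b(X)$ that is bijective on finitely generated separable extensions of $k$ [AM, §6.2].

**Lemma 1.** Let $F\to G$ be a map of sheaves of sets, with $G$ $\mathbb A^1$-invariant. Let $F'$ be the preimage of a subsheaf $G'\subset G$. Then $\pi(F')\to\pi(F)$ and $\mathcal S(F')\to\mathcal S(F)$ are injective, and their images are the preimages of $G'$.

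*Proof.* The inclusion $G'\to G$ is an $\mathbb A^1$-covering, so $LF'=LF\times_GG'$ by [GW, Proposition 3.4]. Here is a direct check. For a presheaf of spaces $\mathcal X$ over $G$, the simplicial space $\mathcal X(V\times\Delta^\bullet)$ is a disjoint union indexed by $G(V)$. Hence $\mathrm{Sing}^{\mathbb A^1}$ commutes with $-\times_GG'$. So do sheafification and filtered colimits.

This proves the claim for $\pi$. For $\mathcal S$, note that a homotopy in $F$ with one end in $F'$ lies entirely in $F'$. ∎

Given $X\to B$ and $\gamma:U\to B$, let $X_\gamma$ be the sheaf $V\mapsto\operatorname{Hom}_B(V,X)$ on $\mathrm{Sm}_U$. If $B$ is $\mathbb A^1$-rigid, Lemma 1 gives
$$\pi(X_\gamma)\hookrightarrow\pi(X)|_U.\tag{1}$$

## 3. The counterexample

### 3.1. A model

Let $Z_1,Z_2$ be reduced closed subschemes of a smooth scheme $U$. Put
$$P=\mathbb P^1_U\setminus\big(\{\infty\}\times Z_1\ \cup\ \{0\}\times Z_2\big),$$
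with coordinate $u=u_0/u_1$, and regard $P$ as a sheaf on $\mathrm{Sm}_U$.

**Proposition 2.** Let $o\in U$, let $R=\mathcal O^h_{U,o}$, and let $I_i\subset R$ be the ideal of $Z_i$. If $o\notin Z_1\cap Z_2$, then $\mathcal S(P)(R)$ is a point. If $o\in Z_1\cap Z_2$, then $P(R)=R^\times$ and
$$\mathcal S(P)(R)=\pi(P)(R)=\big(R/(I_1+I_2)\big)^\times .$$

The computation of $\mathcal S$ is essentially [BS2, Proposition 4.10]. The new point is the computation of $\pi$.

*Proof.* Suppose $o\notin Z_2$. A section that is finite at $o$ is linearly homotopic to $1$. If a section is infinite at $o$, then $o\notin Z_1$, so $P_R=\mathbb P^1_R$ and we use the coordinate $1/u$. The case $o\notin Z_1$ is symmetric.

Now let $o\in Z_1\cap Z_2$. The closed fibre of $P_R$ is $\mathbb G_m$, so $P(R)=R^\times$. If $u'-u\in I_2$, then $u+T(u'-u)$ is a homotopy in $P$. If $u'-u\in I_1$, the same works in the coordinate $1/u$. Thus units congruent modulo $I_1+I_2$ are chain homotopic.

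For the converse, let $\mathcal G(V)$ be the groupoid of triples $(\mathcal L,\tau_1,\tau_2)$, where $\mathcal L$ is a line bundle on $V\in\mathrm{Sm}_U$ and $\tau_i$ trivializes it on $V\times_UZ_i$. This is a stack. The pullback functor $\mathcal G(V)\to\mathcal G(V\times\mathbb A^1)$ is an equivalence:

- It is fully faithful because $\mathcal O(V\times\mathbb A^1)^\times=\mathcal O(V)^\times$.
- Every line bundle on $V\times\mathbb A^1$ comes from $V$, because $V$ is regular.
- The trivializations then descend as well. Indeed $V\times_UZ_i$ is smooth over $Z_i$, hence reduced, so its units are $\mathbb A^1$-invariant.

The triple $(\mathcal O(1),u_1,u_0)$ defines a map $P\to\mathcal G$, which sends $u\in R^\times$ to $(R,1,u)$. Suppose $u$ and $u'$ agree in $\pi(P)(R)$. By fact 2, $(R,1,u)\cong(R,1,u')$. So there is a unit $\lambda$ with $\lambda\equiv1 \pmod{I_1}$ and $\lambda u\equiv u'\pmod{I_2}$. Hence $u\equiv u'\pmod{I_1+I_2}$. ∎

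**Proposition 3.** Let $a\in\mathcal O(U)$ vanish on the set $Z_1\cap Z_2$, and suppose $a\notin I_1+I_2$ at some $o\in Z_1\cap Z_2$. Then there is $h\in\pi(P)(U\times\mathbb A^1)$ with $h(0)\ne h(1)$.

*Proof.* Cover $U\times\mathbb A^1$ by
$$W_1=\{1+aT\neq0\},\qquad W_2=\big(U\setminus(Z_1\cap Z_2)\big)\times\mathbb A^1 .$$
Take the section $1+aT$ of $P$ on $W_1$, and the section $1$ on $W_2$. By Proposition 2, applied over $W_2$, every stalk of $\mathcal S(P)$ on $W_2$ is a point. So the two sections glue in $\mathcal S(P)$. The ends of the resulting section have germs $1$ and $1+a$ at $o$. By Proposition 2, these differ in $\pi(P)$. ∎

### 3.2. The model covers the surface

Let $B$ be a smooth curve with a function $t$ whose divisor is a rational point $b$. The blow-up of $B\times\mathbb P^1$ at $(b,0)$ is
$$Y=\{x_0y_0=t\,x_1y_1\}\subset B\times\mathbb P^1\times\mathbb P^1 .$$
Put $x=x_0/x_1$, $y=y_0/y_1$ and $E=\{t=0,\ x=0\}$.

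Let $U$ be smooth and connected, and let $\gamma:U\to B$ satisfy $\gamma^*t\neq0$. For $V\in\mathrm{Sm}_U$ put
$$\mathcal D(V)=\{\text{divisors }D\text{ on }V:\ 0\le D\le\operatorname{div}(t)\}.$$
Since $t$ is a non-zero-divisor on every such $V$, this is a sheaf on $\mathrm{Sm}_U$. It is $\mathbb A^1$-invariant, because the components of $\operatorname{div}(t)$ on $V\times\mathbb A^1$ come from $V$.

**Lemma 4.** Suppose $\gamma^*t=\alpha\beta$ with $\alpha,\beta\in\mathcal O(U)$. Put $Z_1=V(\alpha)_{\rm red}$ and $Z_2=V(\beta)_{\rm red}$. Then
$$\iota:P\to Y_\gamma,\qquad u\mapsto(x,y)=(\alpha u,\ \beta/u),$$
identifies $P$ with the fibre over $\operatorname{div}(\alpha)$ of the map $Y_\gamma\to\mathcal D$, $s\mapsto s^*E$. Consequently $\pi(P)\to\pi(Y_\gamma)$ is injective.

*Proof.* The formulas $[\alpha u_0:u_1]$ and $[\beta u_1:u_0]$ have no base points on $P$, so $\iota$ is defined. It is injective on sections, since $u=x/\alpha$ generically.

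The following three charts cover $Y$.

| Chart | Equation of $E$ | Meaning of $s^*E=\operatorname{div}(\alpha)$ | Corresponding $u$ |
|---|---|---|---|
| $x,y\ne\infty$ | $x$ | $x/\alpha$ is a unit | $u$ is a unit |
| $y\neq0$ | $t$ | $\beta$ is a unit | $u=\beta/y$ is regular |
| $x\ne0$ | $1$ | $\alpha$ is a unit | $1/u=\alpha/x$ is regular |

In each case $u$ is a section of $P$ with $\iota(u)=s$. Conversely, every section of $P$ is locally of one of these three forms. The last assertion follows from Lemma 1. ∎

### 3.3. Proof of Theorem A

Choose a neighbourhood $B^\circ$ of $b$ and an étale map $t:B^\circ\to\mathbb A^1$ vanishing only at $b$. Form the fibre product of $t$ with
$$\mathbb A^2\to\mathbb A^1,\qquad(a,c)\mapsto c(c-a^2).$$
It is étale over $\mathbb A^2$. Let $U$ be the connected component of $o=(b,0,0)$, and let $\gamma:U\to B$ be the projection.

Take $\alpha=c$ and $\beta=c-a^2$. Then $Z_1$ and $Z_2$ are smooth curves tangent at $o$, and $I_1+I_2=(c,a^2)$. The function $a$ vanishes on the set $Z_1\cap Z_2$ but does not lie in this ideal. Proposition 3 and Lemma 4 give
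$$h\in\pi(Y_\gamma)(U\times\mathbb A^1)\quad\text{with}\quad h(0)\neq h(1).\tag{2}$$
So far we have not used that $B$ is rigid. Since $Y_\gamma=X_\gamma$, the two ends remain distinct in $\pi(X)(U)$ by (1). ∎

The proof applies to any $X\to B$ that is isomorphic to $Y$ over a neighbourhood of $b$.

**Remark 5 (the conflict with [BS1]).** Sections like $x=c$ and $x=c(1+a)$ were already known to differ in $\mathcal S(X)$ and to agree in $\mathcal S(\mathcal S(X))$ [BS2, Pa]. To deduce that they agree in $\pi(X)$, [BS1] uses [BHS, Lemma 4.1]. That lemma requires an elementary Nisnevich cover of $U\times\mathbb A^1$ and a chain of homotopies defined on the *whole* overlap. Proposition 2 shows that no such data exist for these two sections.

For our cover, the obstruction can be seen directly. A chain on $W_1\cap W_2$ would give, through $\mathcal G$, a unit equal to $1$ over $Z_1$ and to $1+aT$ over $Z_2$. Every unit on $W_1\cap W_2$ has the form $\lambda(1+aT)^m$ with $\lambda\in\mathcal O(U)^\times$. The first condition forces $m=0$, and the second forces $m=1$.

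Our theorems also contradict [BS2, Theorem 2] and the invariance statements for threefolds in [Pa]. No proof here relies on [BS1], [BS2] or [Pa].

## 4. Rationally connected varieties

Let $X$ be smooth, projective and geometrically rationally connected, of dimension $d$, over a field $\kappa$ of characteristic 0. Let $x\in X(\kappa)$.

**Proposition 6.** The canonical map $\operatorname{Spec}\mathcal O^h_{X,x}\to X$ is chain homotopic to the constant map $x$.

Kollár [Ko2] used combs to prove that points over a henselian discrete valuation ring with the same reduction are R-equivalent over the fraction field. We need homotopies over the ring itself, in any dimension.

Let $N$ be the henselization of $X\times\mathbb A^1_t$ at $(x,0)$. A *flow with velocity* $e\in T_xX$ is a morphism $\Phi:N\times\mathbb A^1_w\to X$ such that
$$\Phi(y,t;0)=y,\qquad\Phi(y,0;w)=y,\qquad\partial_t\Phi(x,0;1)=e.$$

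**Lemma 7.** Let $\kappa'/\kappa$ be a finite extension. Let $\varphi:\mathbb P^1_{\kappa'}\to X_{\kappa'}$ be a free curve with $\varphi(0)=x$ and $\varphi'(0)=v$. Then there is a flow with velocity $\operatorname{Tr}_{\kappa'/\kappa}(v)$.

*Proof.* **The comb.** Choose $q\in\kappa'^\times$ with $\kappa(q^2)=\kappa'$. Then $z=q$ and $z=-q$ define two distinct closed points of $\mathbb P^1_z$, each with residue field $\kappa'$. Rescale the parameter of $\varphi$ so that $\varphi'(0)=v':=-q^2v/2$.

Let $\mathcal C\to\mathbb A^1_\varepsilon$ be the blow-up of $\mathbb P^1_z\times\mathbb A^1_\varepsilon$ at the two points $(\pm q,0)$. Its fibre $\mathcal C_0$ consists of a handle $\Gamma=\mathbb P^1_z$ and two teeth $\Gamma_\pm\cong\mathbb P^1_{\kappa'}$. The tooth $\Gamma_\pm$ has coordinate $\lambda=\varepsilon/(z\mp q)$ and meets $\Gamma$ at $\lambda=0$.

The involution $\sigma(z,\varepsilon)=(-z,-\varepsilon)$ exchanges the teeth and respects their coordinates. Define $f_0:\mathcal C_0\to X$ to be the constant $x$ on $\Gamma$ and $\varphi$ on each tooth. Then $f_0$ is $\sigma$-invariant.

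**Equivariant smoothing.** Let $p$ be the section $z=0$. There is an exact sequence
$$0\to\bigoplus_\pm\varphi^*T_X(-1)\to f_0^*T_X(-p)\to\mathcal O_\Gamma(-1)^d\to0 .$$
Since $\varphi$ is free, it gives $H^1(\mathcal C_0,f_0^*T_X(-p))=0$. Hence evaluation along $p$,
$$\operatorname{ev}:\operatorname{Hom}_{\mathbb A^1}(\mathcal C,X\times\mathbb A^1)\to X\times\mathbb A^1_\varepsilon,$$
is smooth at $[f_0]$ [Ko1, II.1.7]. The involution acts on the source, fixes $[f_0]$, and covers $(y,\varepsilon)\mapsto(y,-\varepsilon)$.

Choose $\sigma$-eigenfunctions in the maximal ideal of $[f_0]$ whose differentials form a basis of the cotangent space of the fibre of $\operatorname{ev}$. Their zero locus is $\sigma$-stable, and it is étale over $X\times\mathbb A^1$ at $[f_0]$. So $\operatorname{ev}$ has an equivariant section over the henselization $\tilde N$ of $X\times\mathbb A^1_\varepsilon$ at $(x,0)$. We obtain a $\sigma$-invariant morphism
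$$f:\mathcal C\times_{\mathbb A^1}\tilde N\to X$$
that extends $f_0$ and satisfies $f(y,\varepsilon;0)=y$.

**Descent.** The substitution $z=\varepsilon w$ avoids the centres of the blow-up. Thus $f(y,\varepsilon;\varepsilon w)$ is a morphism $\tilde N\times\mathbb A^1_w\to X$. It is invariant under $\varepsilon\mapsto-\varepsilon$, with $w$ fixed. The quotient of $\tilde N$ by this involution is $N$, with $t=\varepsilon^2$. So the morphism descends to $\Phi:N\times\mathbb A^1\to X$. The first two flow identities hold because $z=0$ when $w=0$ or $\varepsilon=0$.

**The velocity.** Restrict to $y=x$, and let $\xi$ be a local function on $X$ vanishing at $x$. Then $\xi\circ f$ is regular near $\Gamma$ and vanishes on $\Gamma$ and on $p$. So $g=(\xi\circ f/\varepsilon)|_\Gamma$ is regular away from the nodes, and $g(0)=0$.

At a node we have $\varepsilon=(z\mp q)\lambda$ and $\xi\circ f=\lambda r$, where $r$ is regular with value $d\xi(v')$ at the node. Hence $g$ has at most a simple pole there, with residue $d\xi(v')$. These conditions determine $g$:
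$$g(z)=\operatorname{Tr}\Big(d\xi(v')\Big(\frac1{z-q}+\frac1{z+q}\Big)\Big),\qquad g'(0)=d\xi(\operatorname{Tr}v).$$
Near $z=\varepsilon=0$ we have $\xi\circ f=\varepsilon z\,(g'(0)+r_1)$ with $r_1\in(\varepsilon,z)$. Setting $z=\varepsilon$ gives $\xi(\Phi(x,t;1))\equiv g'(0)\,t \pmod{t^2}$, as required. ∎

*Proof of Proposition 6.* Over $\bar\kappa$ there is a very free curve $\varphi$ with $\varphi(0)=x$ [Ko1, IV.3.9]. Since $H^1(\varphi^*T_X(-2))=0$, the tangent vectors at $0$ of its deformations fixing $x$ fill a dense subset of the tangent space. So, for some finite extension $\kappa'$, tangent vectors of free curves span $T_xX\otimes\kappa'$.

These vectors can be rescaled by $\kappa'^\times$, and the trace is surjective. Lemma 7 therefore gives flows $\Phi_1,\dots,\Phi_d$ whose velocities $e_1,\dots,e_d$ form a basis of $T_xX$.

Let $A$ be the henselization of $\mathbb A^d$ at $0$, with coordinates $t_i$. Define maps $A\to X$ by
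$$y_0=x,\qquad y_i=\Phi_i(y_{i-1},t_i;1).$$
Each sends the closed point to $x$, so the next one is defined. The flow $\Phi_i$ gives a homotopy from $y_{i-1}$ to $y_i$. The differential of $y_d$ at $0$ is $\sum e_i\,dt_i$. Hence $y_d$ identifies $A$ with $\operatorname{Spec}\mathcal O^h_{X,x}$. ∎

*Proof of Theorem B.* Let $R$ be a henselian local ring of a smooth $k$-scheme. In characteristic 0, its residue field $\kappa$ lifts to a subfield of $R$ containing $k$.

A point of $X(R)$ with reduction $x$ factors through $\operatorname{Spec}\mathcal O^h_{X_\kappa,x}$. By Proposition 6 it is chain homotopic to the constant point $x$. Hence
$$\mathcal S(X)(R)\to\mathcal S(X)(\kappa)$$
is bijective. Since $X$ is proper, the target is the set of R-equivalence classes.

The target also equals $\pi^b(X)(\kappa)$, and the map factors through $\pi^b(X)(R)$. So $\mathcal S(X)\to\pi^b(X)$ is injective on stalks. By facts 3 and 2, $\mathcal S(X)$ is $\mathbb A^1$-invariant and equals $\pi(X)$. ∎

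## 5. Proof of Theorem C

Rational connectedness is a birational invariant, so one direction follows from Theorem B.

Suppose $X$ is not rationally connected. The base of its maximal rationally connected fibration has positive dimension and is not uniruled ([Ko1, IV.5], [GHS, Corollary 1.4]). After replacing $X$ by a birational model, we have a surjective morphism $f:X\to B$ with $B$ smooth, projective, non-uniruled and of positive dimension. All rational curves of $B$ lie in a countable union $\Sigma$ of proper closed subsets.

**Two blow-ups.** Choose a point of $X$ outside $f^{-1}(\Sigma)$ at which $df\ne0$. Take a general pencil of hyperplane sections whose base locus $Z$ contains this point. Then $Z$ is smooth, of dimension $\dim X-2\ge1$. It contains a smooth connected locally closed curve $C$ through the point on which $f$ is nonconstant. The set $C\cap f^{-1}(\Sigma)$ is countable.

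Let $X_1=\mathrm{Bl}_ZX$, and let $g:X_1\to\mathbb P^1$ be the pencil. The exceptional divisor is $Z\times\mathbb P^1$, and on it $g$ is the second projection. We may assume that $0$ is a regular value of $g$.

Let $D\subset B$ be a general very ample divisor. By Bertini's theorem, $W=f^{-1}(D)\cap g^{-1}(0)$ is smooth of codimension 2 in $X_1$, and $f^{-1}(D)$ meets $C$ transversally. Shrink $C$ so that this intersection is a single point $p$. Put
$$Y=\mathrm{Bl}_{(p,0)}(C\times\mathbb P^1),\qquad X'=\mathrm{Bl}_WX_1,\qquad Q=\mathrm{Bl}_{D\times0}(B\times\mathbb P^1).$$
The ideal of $D\times0$ pulls back to the ideal of $W$, and then to that of $(p,0)$. So there are morphisms $Y\to X'\to Q$. The local equation $xy=t$ shows that their composite identifies $Y$ with $Q\times_BC$.

**A nonconstant homotopy.** Take the dominant map $\gamma:U\to C$ and the section $h$ of (2), constructed for the curve $C$. Put $\delta=f\gamma$, so that $Y_\gamma=Q_\delta$. It suffices to prove that $\pi(Q_\delta)\to\pi(Q)|_U$ is injective. Then the ends of $h$ are distinct in $\pi(Q)$, and hence in $\pi(X')$.

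By Lemma 1, it is enough to show that the subsheaf $\{\delta\}\subset B|_U$ is the full preimage of its image in $\pi^b(B)|_U$. Suppose, to the contrary, that $V\in\mathrm{Sm}_U$ is connected and that some $\delta'\ne\delta|_V$ in $B(V)$ has the same image.

By fact 4, the two points are joined by a chain of affine lines over $\mathbb C(V)$. So a nonconstant affine line over $\mathbb C(V)$ passes through $\delta$. Spreading out, $\delta(v)\in\Sigma$ for all complex points $v$ of a dense open subset of $V$. This is impossible, since $V\to C$ is dominant and $C\cap f^{-1}(\Sigma)$ is countable. ∎

## 6. Surfaces

In this section $k$ is algebraically closed of characteristic 0.

**Proposition 8.** Let $B$ be a smooth connected $\mathbb A^1$-rigid curve, and let $X\to B$ be obtained from a $\mathbb P^1$-bundle by finitely many point blow-ups. If no fibre has exactly two components, then $\mathcal S(X)$ is $\mathbb A^1$-invariant.

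*Proof.* Let $U$ be smooth and connected, let $h\in\mathcal S(X)(U\times\mathbb A^1)$, and let $R=\mathcal O^h_{U,o}$. We show that $h(0)=h(1)$ over $R$.

Since $B$ is rigid, $h$ lies over some $\gamma:U\to B$. If $\gamma$ is constant, all sections over $R$ are chain homotopic, because the fibre is a connected union of projective lines. The same conclusion holds if the fibre over $\gamma(o)$ is smooth, because then $X_R=\mathbb P^1_R$.

So assume that $\gamma$ is dominant and that the fibre $X_b$ over $b=\gamma(o)$ has at least three components. It is a normal crossing tree of projective lines. After shrinking $B$ and $U$, it is the only singular fibre, and $b=\operatorname{div}(t)$.

**Step 0: a good coordinate.** Each component $E$ of $X_b$ gives a map $X_\gamma\to\mathcal D$, $s\mapsto s^*E$. By Lemma 1 there are divisors $D_E$ on $U$ such that $h$ is a section of $\mathcal S(F)$, where
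$$F=\{s\in X_\gamma:\ s^*E=D_E\text{ for all }E\}.$$
Shrink $U$ so that every nonzero $D_E$ contains $o$. Then $\mathcal E=\{E:D_E\ne0\}$ consists of one component or of two adjacent components. Sections of $F$ avoid all other components.

We claim that, after shrinking $B$, there is a contraction $\rho:X\to B\times\mathbb P^1$ such that sections of $F$ avoid $\rho^{-1}(b,\infty)$. Take any contraction, and let $E_0$ be the component that it does not contract.

- If $E_0\notin\mathcal E$, put $\infty$ at a general point.
- If $E_0\in\mathcal E$ meets some $E\notin\mathcal E$, put $\infty$ at $\rho(E)$. The branch of the tree lying over this point contains no member of $\mathcal E$.

Otherwise $\mathcal E=\{E_0,E_1\}$ and $E_0$ meets only $E_1$. There are at least two choices of $E_0$, since either component of the fibre after the first blow-up can be contracted. If both choices failed, $X_b$ would have only two components. This proves the claim.

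Write $\rho$ as the blow-up of an ideal $\mathfrak a$ containing a power of $t$. Consider maps to $B\times\mathbb P^1$ from regular schemes on which $t$ is a non-zero-divisor. Such a map *lifts* to $X$ exactly when it pulls $\mathfrak a$ back to an invertible ideal. Lifts are unique, and their existence descends along faithfully flat maps.

**Step 1: purity.** *Let $A$ be a regular local ring over $B$ with $t\neq0$, and let $z,e\in A$. Suppose that $z$ lifts, and that $z+ev$ lifts over $A_{\mathfrak p}[v]$ for every height-one prime $\mathfrak p\ni t$. Then $z+ev$ lifts over $A[v]$.*

We lift through the point blow-ups one at a time. The next centre pulls back to a locally two-generated ideal $J\ni t$ of the factorial ring $A[v]$. Write $J=rJ'$ with $r\in A[v]$ and $V(J')$ of codimension $\ge2$. By Krull's theorem, every minimal prime of $J'$ has height 2.

By hypothesis, none of these primes lies over a prime of $A$ of height $\le1$. So each has the form $\mathfrak q[v]$ with $\mathfrak q$ of height 2. Thus the zero set of $J'|_{v=0}$ has pure codimension 2. But $J'|_{v=0}$ is principal, because $z$ lifts. Hence $J'=(1)$, and the map lifts through this blow-up.

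**Step 2: discs.** Let $O$ be a discrete valuation ring over $B$, with uniformizer $\varpi$ and $0\ne t\in(\varpi)$. For $z\in O$, let $n(z)$ be the least $n\ge0$ such that $z+\varpi^nv$ lifts over $O[v]$. It exists because $\mathfrak a$ contains a power of $t$. Put $\Delta(z)=z+\varpi^{n(z)}O$. Then:

(a) If $z'\in\Delta(z)$, then $\Delta(z')=\Delta(z)$.

(b) The number $n(z)$ is unchanged by an extension of discrete valuation rings with the same uniformizer.

(c) If $H:\mathbb A^1_O\to\mathbb P^1$ lifts and avoids $\infty$ on the special fibre, then $\Delta(H(0))=\Delta(H(1))$.

For (a), translating $v$ gives $n(z')\le n(z)$. Then $z\in\Delta(z')$, and we conclude by symmetry. Statement (b) is flat descent.

For (c), assume $H$ is nonconstant. Near the special fibre write $H=H(0)+\varpi^mg$, with $g$ regular and not divisible by $\varpi$. The reduction of $g$ is a nonzero polynomial vanishing at $0$, so it is nonconstant. Therefore $g$, as a map to $\mathbb A^1_O$, is flat along the special fibre and surjective on special fibres. By descent, $H(0)+\varpi^mv$ lifts. So $H(1)\in\Delta(H(0))$, and (a) applies.

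**Step 3: straightening $h$.** Represent $h$ by a section of $F$ on a Nisnevich cover of $U\times\mathbb A^1$. Lift the sections $T=0$ and $T=1$ over $R$ to this cover. This gives representatives of $h(0)$ and $h(1)$, which by Step 0 have coordinates $z,z'\in R$.

It suffices to prove $z'\in\Delta(z)$ over $O=R_{\mathfrak p}$, for each height-one prime $\mathfrak p\ni t$. Indeed, Step 1 then shows that the homotopy $z+(z'-z)v$ lifts to $X$.

After base change to $O$ and shrinking, the cover gives étale maps $V_i\to\mathbb A^1_O$ covering the special fibre. Each $V_i$ has irreducible special fibre and carries a regular function $z_i$ that lifts. The special fibres of any two $V_i$ have nonempty fibre product over the affine line.

At a generic point of the special fibre of such an overlap, $z_i$ and $z_j$ are chain homotopic in $F$ over the henselian local ring. By (b) and (c), the number $n=n(z_i)$, computed at the generic point of the special fibre of $V_i$, is independent of $i$. Moreover $z_i\equiv z_j\pmod{\varpi^n}$ at those generic points, and hence on the whole overlap by normality. By étale descent, the $z_i$ define an element of $(O/\varpi^n)[T]$. Choose $H\in O[T]$ representing it.

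By Step 1, applied to the local rings of $V_i$, the map $z_i+\varpi^nv$ lifts on $V_i\times\mathbb A^1$. Since $H\equiv z_i\pmod{\varpi^n}$, it follows that $H$ lifts. Restricting to the two end sections also gives $H(0)\in\Delta(z)$ and $H(1)\in\Delta(z')$. Now (a) and (c) give $\Delta(z)=\Delta(z')$. ∎

*Proof of Theorem D.* If $X$ is not uniruled, then $\mathcal S(X)=\pi(X)$ is $\mathbb A^1$-invariant by [BHS, Theorem 3.14 and Corollary 3.15]. If $X$ is rational, Theorem B applies. Otherwise $X$ is an iterated blow-up of a $\mathbb P^1$-bundle over a curve $B$ of positive genus.

Near a fibre with exactly two components, $X$ is the surface $Y$ of §3.2. If such a fibre exists, $\pi(X)$ is not $\mathbb A^1$-invariant by §3.3. If none exists, Proposition 8 and fact 2 give invariance.

It remains to prove that $\mathcal S(X)\to\pi(X)$ is always injective. Let $s,s'\in X(\mathcal O^h_{U,o})$ agree in $\pi(X)$. Replacing $U$ by a Nisnevich neighbourhood of $o$, we may assume they are defined on $U$ and lie over the same $\gamma$. As before, we may assume $\gamma$ is nonconstant.

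If the fibre over $\gamma(o)$ does not have exactly two components, delete all fibres that do, and apply Lemma 1 and Proposition 8. Otherwise $s^*E=s'^*E=\operatorname{div}(\alpha)$ near $o$, for some $\alpha$ dividing $\gamma^*t$. By Lemma 4, $s$ and $s'$ are sections of $P$ that agree in $\pi(P)$. By Proposition 2, they are chain homotopic. ∎

## References

- [AM] A. Asok, F. Morel, *Smooth varieties up to $\mathbb A^1$-homotopy and algebraic h-cobordisms*, Adv. Math. 227 (2011), 1990–2058.
- [Ay] J. Ayoub, *Counterexamples to F. Morel's conjecture on $\pi_0^{\mathbb A^1}$*, C. R. Math. 361 (2023), 1087–1090.
- [BHS] C. Balwe, A. Hogadi, A. Sawant, *$\mathbb A^1$-connected components of schemes*, Adv. Math. 282 (2015), 335–361.
- [BR] C. Balwe, B. Rani, *Naive $\mathbb A^1$-connectedness of retract rational varieties*, arXiv:2307.04371.
- [BS1] C. Balwe, A. Sawant, *$\mathbb A^1$-connected components of ruled surfaces*, Geom. Topol. 26 (2022), 321–376; arXiv:1911.05549.
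- [BS2] C. Balwe, A. Sawant, *Naive $\mathbb A^1$-homotopies on ruled surfaces*, arXiv:2002.08761.
- [Ch] U. Choudhury, *Connectivity of motivic H-spaces*, Algebr. Geom. Topol. 14 (2014), 37–55.
- [CMR] U. Choudhury, A. Mandal, B. Roy, *$\mathbb A^1$-fibration in algebraic geometry and $\mathbb A^1$-homotopy type*, arXiv:2608.10966.
- [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003), 57–67.
- [GW] M. Giustetto, T. Wittich, *On the notion of $\mathbb A^1$-coverings*, arXiv:2610.26345.
- [Ko1] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [Ko2] J. Kollár, *Specialization of zero cycles*, Publ. Res. Inst. Math. Sci. 40 (2004), 689–708.
- [Mo] F. Morel, *$\mathbb A^1$-Algebraic Topology over a Field*, Lecture Notes in Math. 2052, Springer, 2012.
- [MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999), 45–143.
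- [Pa] R. Pawar, *$\mathbb A^1$-connected components of blow-up of threefolds fibered over a surface*, arXiv:2009.09424.
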